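\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{defi}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Op}{\operatorname{Op}}

\begin{document}

\title[Stability of the Blandford--Znajek magnetosphere]
{Global stability of the Blandford--Znajek magnetosphere on slowly rotating Kerr--de Sitter black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that force-free electrodynamics on a slowly rotating Kerr--de Sitter black hole has a global solution for every datum close to a magnetic monopole. No symmetry is assumed. All solutions with the same flux converge exponentially to one stationary axisymmetric field, which extracts energy from the hole at the rate predicted by Blandford and Znajek. The main difficulty is that the system is quasilinear and has two degenerate families of waves. The Alfv\'en waves follow the unknown magnetic field, and the fast waves are trapped near the photon sphere. Following Xu and Zhang's treatment of non-resistive MHD, we differentiate along the frozen-in field. We also use a cancellation in the equation for the magnetic pressure. This yields one commutator adapted to both families, and an $L^1$ in time bound for the time derivative of the field. The stationary field is then obtained as a limit.
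\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the long time behavior of the force-free system on a rotating black hole:
\begin{equation}\label{FF}
\left\{\begin{aligned}
&dF=0,\qquad F_{\mu\nu}J^\nu=0,\qquad J_\nu:=\na^\mu F_{\mu\nu},\\
&F\wedge F=0,\qquad F_{\mu\nu}F^{\mu\nu}>0,\\
&F|_{t=0}=F_0.
\end{aligned}\right.
\end{equation}
Here the $2$-form $F$ is the electromagnetic field and $J$ is, up to sign, the current. System \eqref{FF} is the limit of relativistic ideal MHD in which the inertia of the plasma is neglected. It is the standard model for the magnetospheres of pulsars and black holes; see the survey \cite{GJ}.

In 1977 Blandford and Znajek \cite{BZ} proposed that a force-free field can extract the rotational energy of a black hole. This is now the usual explanation of relativistic jets. Their basic example is a formal expansion, in the spin, around a magnetic monopole. It leaves two questions: does the stationary field exist, and do nearby solutions converge to it?

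The expansion has been carried to higher order \cite{TN}, its consistency has been questioned \cite{GHO}, and matched asymptotics have restored it at the formal level \cite{ACCGG}. Simulations converge to it \cite{Ko,MG}, and a perturbative mode analysis finds no growing mode \cite{YZ}. The rigorous theory of \eqref{FF} that we know of is local in time \cite{PM,CR}. In general the condition $F_{\mu\nu}F^{\mu\nu}>0$, on which hyperbolicity depends, can be lost; see \cite{Mi} for a recent discussion. We know of no earlier proof of nonlinear stability for a force-free magnetosphere, even without rotation or under a symmetry assumption. We answer both questions when the cosmological constant is positive and the spin is small.

\medbreak
Quasilinear wave equations on Kerr--de Sitter space, including the Einstein equations, were treated by Hintz and Vasy \cite{HV1,HV2}. Their operators have scalar principal part, which \eqref{FF} does not. Besides the light cone, it has Alfv\'en characteristics. These depend on the solution, touch the light cone, and give no control of derivatives across the magnetic field.

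Xu and Zhang \cite{XZ}, following \cite{LXZ}, met the same degeneracy in viscous non-resistive MHD. With Lagrangian labels adapted to the initial magnetic field, their system becomes
\begin{equation}\label{XZeq}
Y_{tt}-\na_Y\cdot\na_YY_t-\p_3^2Y+\na_Yq=0 .
\end{equation}
We use one feature of their argument: the derivative along the frozen-in field commutes with the material derivative. Two other features have analogues here. First, the highest order terms cancel in the equation for the total pressure $q$. Second, the nonlinear estimates close through an $L^1$ in time bound for a time derivative, while the deformation is only kept bounded. In our problem the expansion between the two horizons takes the place of viscosity.

\medbreak
We now describe the spacetime. Fix $M,\Lambda>0$ with $9\Lambda M^2<1$, and let the spin $a$ be small. Put
\begin{gather*}
\Delta=(r^2+a^2)\Bigl(1-\frac{\Lambda r^2}3\Bigr)-2Mr,\qquad \varrho^2=r^2+a^2\cos^2\vartheta,\\
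\Delta_\vartheta=1+\frac{\Lambda a^2}{3}\cos^2\vartheta,\qquad \Xi=1+\frac{\Lambda a^2}3 .
\end{gather*}
The event horizon and the cosmological horizon lie at the two largest zeros $r_H<r_C$ of $\Delta$. Fix $[r_1,r_2]\subset(0,\infty)$ containing these zeros in its interior when $a=0$. On this interval $V_a=\Delta/r^4$ has one critical point, a nondegenerate maximum. Hence there is a smooth increasing function $w_a(r)$ with $1-w_a^2=V_a/\max V_a$. Starting from Boyer--Lindquist coordinates, set
\[
t=t_{BL}-\int\frac{\Xi(r^2+a^2)w_a}{\Delta}\,dr,\qquad \varphi=\varphi_{BL}-\int\frac{\Xi aw_a}{\Delta}\,dr .
\]
For $\zeta=\sigma\,dt+\xi_r\,dr+\xi_\vartheta\,d\vartheta+m\,d\varphi$, the Kerr--de Sitter metric $\mathbf g$ is then given by
\begin{equation}\label{metric}
\begin{aligned}
&\varrho^2\mathbf g^{-1}(\zeta,\zeta)=\Delta\xi_r^2-2w_a\Upsilon\xi_r-\frac{1-w_a^2}{\Delta}\Upsilon^2+\mathcal K_a,\\
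&\Upsilon=\Xi\bigl((r^2+a^2)\sigma+am\bigr),\qquad
\mathcal K_a=\Delta_\vartheta\xi_\vartheta^2+\frac{\Xi^2(a\sigma\sin^2\vartheta+m)^2}{\Delta_\vartheta\sin^2\vartheta}.
\end{aligned}
\end{equation}
It is smooth on $\mathcal M=[0,\infty)\times[r_1,r_2]\times S^2$ and depends smoothly on $a$. The slices $t=\text{const}$ and the two lateral boundaries are spacelike, and no boundary condition is needed. The monopole is the area form $\omega=\sin\vartheta\,d\vartheta\wedge d\varphi$. It solves \eqref{FF} when $a=0$.

\begin{defi}\label{adm}
A section $F_0$ of $\Lambda^2T^*\mathcal M$ over $\{t=0\}$ is admissible if $F_0\wedge F_0=0$, its pullback to $\{t=0\}$ is closed, and $\int_{S^2}F_0=4\pi$.
\end{defi}

The first two conditions are the constraints $E\cdot B=0$ and $\dv B=0$. The third only fixes the unit of flux, since \eqref{FF} is invariant under $F\mapsto cF$. Our main result is the following.

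\begin{thm}\label{th1}
Let $k\ge2$ be an integer. There are an integer $N$ and constants $\varepsilon_0,\alpha,C>0$ such that the following holds for $|a|\le\varepsilon_0$.
\begin{enumerate}
\item The equations \eqref{FF} have a stationary axisymmetric solution $F_a$ with flux $4\pi$ and $\|F_a-\omega\|_{C^k}\le C|a|$.
\item For every admissible $F_0$ with $\|F_0-\omega\|_{H^N}\le\varepsilon_0$, the problem \eqref{FF} has a unique global solution $F\in C([0,\infty);H^N)$. For all $t\ge0$,
\begin{align}
\|F(t)-F_a\|_{C^k}&\le Ce^{-\alpha t}\bigl(\|F_0-\omega\|_{H^N}+|a|\bigr),\label{conv}\\
\|F(t)-F_a\|_{H^1}&\le Ce^{-\alpha t}\|F_0-F_a\|_{H^2}.\label{stab}
\end{align}
\end{enumerate}
In particular, $F_a$ is the only stationary solution with such a datum.
\end{thm}

The horizons rotate with angular velocities $\Omega_H=a/(r_H^2+a^2)$ and $\Omega_C=a/(r_C^2+a^2)$. Let $\mathcal P_E$ and $\mathcal P_L$ be the outward fluxes, per unit of $t$, of the energy and angular momentum of $F_a$ associated with $\p_t$ and $\p_\varphi$. We use Heaviside units.

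\begin{thm}\label{th2}
The field lines of $F_a$ rotate with angular velocity $\Omega_F=\frac12(\Omega_H+\Omega_C)+O(a^2)$. Moreover
\[
\mathcal P_E=\frac{2\pi}{3}\bigl(\Omega_H^2-\Omega_C^2\bigr)+O(|a|^3),\qquad
\mathcal P_L=\frac{4\pi}{3}\bigl(\Omega_H-\Omega_C\bigr)+O(a^2).
\]
Thus $\mathcal P_E>0$ for small $a\neq0$.
\end{thm}

\begin{rmk}
(1) Setting $\Omega_C=0$ gives the formulas of \cite{BZ}. By \eqref{conv}, every solution in Theorem \ref{th1} approaches the same rate of energy extraction.

(2) The proof needs $\Lambda>0$ and small $a$. It does not cover the asymptotically flat case, large spin, or the split monopole, which carries a current sheet.
\end{rmk}

\noindent{\bf Notation.} Unless a spacetime region is indicated, the norms $H^j$ and $C^j$ are taken on a slice $t=\text{const}$. We write $\na_S$ and $\dv_S$ for the gradient and divergence on the unit sphere, and $A\lesssim B$ for $A\le CB$. The symbol $O(\delta)$ denotes a coefficient bounded by $C\delta$ together with a fixed finite number of its derivatives. Constants may depend on $M,\Lambda,r_1,r_2$, but never on the length of the time interval.

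\section{Lagrangian formulation of \eqref{FF}}\label{sect2}

System \eqref{FF} is conformally invariant. Until Section \ref{sect6} we therefore use the metric $g=\varrho^{-2}\mathbf g$ and its connection $\na$. Choose the unit of length so that $\max V_0=\frac1{27M^2}-\frac\Lambda3=1$, and put
\[
x=\frac1{3M}-\frac1r\in I,\qquad y=\frac{3M}r=1-3Mx,
\]
where $I$ is the image of $[r_1,r_2]$. Then
\begin{equation}\label{w}
w:=w_0=x\sqrt{1-2Mx},\qquad V:=V_0=1-w^2,\qquad w'=\frac{y}{\sqrt{1-2Mx}}>0 .
\end{equation}
At both ends of $I$ we have $|w|>1$. By \eqref{metric}, $g=g_0+O(a)$, where
\[
g_0=-dt^2+(dx-w\,dt)^2+g_{S^2}.
\]
The form $\omega$ is parallel for $g_0$. The vector fields $n_0=\p_t+w\p_x$ and $e_0=\p_x$ are orthonormal for $g_0$, and
\begin{equation}\label{frame0}
[n_0,e_0]=-w'e_0,\qquad \dv n_0=w',\qquad \dv e_0=0 .
\end{equation}

We parametrize the forms near $\omega$ with $F\wedge F=0$ by small sections $U=(\Theta-1,E_n,E_e)$ of $\R\oplus TS^2\oplus TS^2$. For $Y,Y'$ tangent to $S^2$, set
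\begin{equation}\label{param}
\begin{aligned}
F(Y,Y')&=\Theta\,\omega(Y,Y'),& F(n_0,e_0)&=\omega(E_n,E_e)/\Theta,\\
F(n_0,Y)&=\omega(Y,E_n),& F(e_0,Y)&=\omega(Y,E_e).
\end{aligned}
\end{equation}
The kernel of $F$ is the timelike plane spanned by $n_0+E_n/\Theta$ and $e_0+E_e/\Theta$. Let $n,e$ be the $g$-orthonormal basis obtained from this pair by Gram--Schmidt. If $dF=0$, then $\mathcal L_nF=0$, and hence
\begin{equation}\label{frozen}
[n,e]\in\ker F .
\end{equation}
This is the freezing-in of the field. The integral surfaces of $\ker F$ are the world sheets of the field lines \cite{Uc,GJ}. The fields $n$ and $e$ are derivatives at fixed Lagrangian label, and correspond to $\p_t$ and $\p_3$ in \eqref{XZeq}. The labels shear as time passes, so we work with these derivatives and not with the labels themselves.

Identify $(\ker F)^\perp$ isometrically with $TS^2$ through the orthogonal factor of the projection. Let $e_1,e_2$ correspond to a local oriented orthonormal frame of $S^2$ that is independent of $t$ and $x$. For a $2$-form $f$ define $[f]=(q,u,v)\in\R\oplus TS^2\oplus TS^2$ by
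\[
q=f(e_1,e_2),\quad u=\bigl(-f(n,e_2),f(n,e_1)\bigr),\quad v=\bigl(-f(e,e_2),f(e,e_1)\bigr).
\]
The remaining component $f(n,e)$ vanishes exactly when $F\wedge f=0$. Introduce the symmetric maps
\[
\mathbb A(q,u,v)=(0,-v,-u),\qquad \mathbb B(\eta)(q,u,v)=(\eta\cdot u,\,q\eta,\,0),
\]
and the operator
\[
\mathcal Df=[\na_nf]+\mathbb A[\na_ef]+\sum_{A=1,2}\mathbb B(e_A)[\na_{e_A}f].
\]
With $j_\nu=\na^\mu f_{\mu\nu}$, its five components are
\begin{equation}\label{comp}
\begin{gathered}
df(n,e_1,e_2),\qquad j(e_2),\qquad -j(e_1),\\
-df(n,e,e_2)+(\na_{e_2}f)(n,e),\qquad df(n,e,e_1)-(\na_{e_1}f)(n,e).
\end{gathered}
\end{equation}
Its principal symbol, acting on $[f]$, is $ip(\zeta)$, where
\begin{equation}\label{symbol}
p(\zeta)=\zeta_n+\zeta_e\mathbb A+\mathbb B(\zeta_\perp),
\end{equation}
and $\zeta_n=\zeta(n)$, $\zeta_e=\zeta(e)$, $\zeta_\perp=(\zeta(e_1),\zeta(e_2))$.

If $a=0$, $F=\omega$ and $f(n,e)=0$, then \eqref{frame0} and \eqref{comp} give $\mathcal Df=P_0[f]$, with
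\begin{equation}\label{P0}
P_0\begin{pmatrix}q\\u\\v\end{pmatrix}=
\begin{pmatrix}n_0q+\dv_Su\\ (n_0+w')u-\p_xv+\na_Sq\\ (n_0+w')v-\p_xu\end{pmatrix}.
\end{equation}
For a displacement $Y$, with $u=n_0Y$, $v=\p_xY$ and $q=-\dv_SY$, this system reduces to $(n_0+w')n_0Y-\p_x^2Y+\na_Sq=0$, the analogue of \eqref{XZeq}.

\begin{lem}\label{local}
For small $a$ and $U$, the equation $\mathcal DF=0$ is equivalent to a quasilinear symmetric hyperbolic system
\begin{equation}\label{sh}
A^\mu(U)\p_\mu U+B(U)=0,
\end{equation}
whose coefficients are smooth, also in $a$, and independent of $t$. The matrices $A^\mu\zeta_\mu$ and $p(\zeta)$ are positive definite for $\zeta=dt$, and for $\zeta=\pm dx$ at the right and left ends of $I$ respectively. For $a=0$, $U=0$ is a solution and the linearization at it is $P_0$. For admissible data, \eqref{sh} is equivalent to \eqref{FF}.
\end{lem}

\begin{proof}
Let $\mathsf M\dot U=[F'(U)\dot U]$. This map is the identity when $a=0$ and $U=0$. Since $[\na_\mu F]-\mathsf M\p_\mu U$ contains no derivative of $U$, the equation $\mathsf M^T\mathcal DF=0$ has the form \eqref{sh}, with $A^\mu\zeta_\mu=\mathsf M^Tp(\zeta)\mathsf M$. The positivity follows from the eigenvalues \eqref{eig} below and from $|w|>1$ on $\p I$. The statement for $a=0$ follows from $\na\omega=0$.

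Differentiating $F\wedge F=0$ gives $(\na_XF)(n,e)=0$ for all $X$. So by \eqref{comp}, $\mathcal DF=0$ means that $\iota_ndF=0$ and $J\in\ker F$. The first condition implies $\mathcal L_ndF=0$. Together with admissibility it also gives $dF=0$ on $\{t=0\}$. Every backward integral curve of $n$ reaches $\{t=0\}$, so $dF=0$ everywhere.
\end{proof}

The standard theory \cite{Ma} now gives local existence and uniqueness in $H^N$ for large $N$. The solution continues as long as $U$ stays small in $C^1$, and it depends differentiably on a parameter in the data, with loss of derivatives. To apply that theory one extends the data beyond $I$; by the positivity on $\p I$ the result does not depend on the extension.

The linearization of \eqref{FF} at a solution $F$, at fixed flux, is
\begin{equation}\label{lin}
df=0,\qquad F\wedge f=0,\qquad F_{\mu\nu}j^\nu+f_{\mu\nu}J^\nu=0,\qquad \int_{S^2}f=0 .
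\end{equation}
The core of the paper is the following estimate. In it, $F$ need not be stationary or decaying.

\begin{thm}\label{T}
There are an integer $k_0$ and constants $\delta,C>0$ with the following property. Let $|a|\le\delta$, and let $F$ solve \eqref{FF} for $0\le t\le T$ with $\|F-\omega\|_{C^{k_0}([0,T]\times I\times S^2)}\le\delta$. Then every $C^3$ solution of \eqref{lin} satisfies
\[
\|f(t)\|_{H^1}\le Ce^{-\delta t}\|f(0)\|_{H^2},\qquad 0\le t\le T .
\]
\end{thm}

Under these hypotheses $\na F=O(\delta)$ and $J=O(\delta)$. From now until the end of Section \ref{sect4} we write
\[
h=(q,u,v)=e^{\delta t}[f].
\]
By \eqref{lin}, the quantities $j(e_A)$ and $(\na_Xf)(n,e)$ are of the form $O(\delta)f$. So \eqref{comp} yields
\begin{equation}\label{P}
Ph=0,
\end{equation}
where $P$ has principal symbol $ip$ and $P-P_0$ has $O(\delta)$ coefficients. The component $q$ measures the variation of the magnetic pressure. It obeys a better equation.

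\begin{lem}\label{pressure}
We have $\Box_gq=O(\delta)h+O(\delta)\p h$. On each sphere,
\begin{equation}\label{poinc}
\int_{S^2}|\na_Sq|^2\ge2\int_{S^2}q^2-C\delta^2\int_{S^2}|h|^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $\langle F,f\rangle=\frac12F^{\mu\nu}f_{\mu\nu}$, so that $q=e^{\delta t}\langle F,f\rangle/\langle F,F\rangle^{1/2}$. Since $f$ and $F$ are closed, the Weitzenb\"ock formula gives
\[
\Box_gf=dj+\mathcal Wf,\qquad \Box_gF=dJ+\mathcal WF,
\]
where $\mathcal W$ is a curvature endomorphism, symmetric for $\langle\cdot,\cdot\rangle$. The second identity shows that $\mathcal WF=O(\delta)$. By the third equation of \eqref{lin},
\[
\langle F,dj\rangle=\na_\mu(F^{\mu\nu}j_\nu)-J^\nu j_\nu=-\na_\mu(f^{\mu\nu}J_\nu)-J^\nu j_\nu .
\]
Thus the second derivatives of $f$ cancel, and every term of
\[
\Box_g\langle F,f\rangle=\langle\Box_gF,f\rangle+2\langle\na^\mu F,\na_\mu f\rangle+\langle F,dj\rangle+\langle\mathcal WF,f\rangle
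\]
is of the form $O(\delta)f+O(\delta)\p f$. The factors $e^{\delta t}$ and $\langle F,F\rangle^{-1/2}=1+O(\delta)$ add terms of the same form.

The flux condition in \eqref{lin} gives $|\int_{S^2}q|\lesssim\delta\|h\|_{L^2(S^2)}$. The first nonzero eigenvalue of the sphere is $2$, and \eqref{poinc} follows.
\end{proof}

\noindent{\bf Scheme of the proof and organization of the paper.}
An energy estimate bounds all of $h$ by $\na_Sq$. A Morawetz estimate for the pressure shows that $x\na_Sq$ is small compared with $h$, but it gives nothing at the photon sphere $x=0$. We fill this gap with an operator $G$, close to $\p_x$, that gains a derivative on solutions of \eqref{P}. The uncertainty principle for $x$ and $G$ then closes the estimate.

For the scalar wave equation on Schwarzschild--de Sitter, a commutator of this kind is due to Mavrogiannis \cite{Mav}, after Holzegel and Kauffman \cite{HK}. The use of a defining function of the unstable manifold goes back to Wunsch and Zworski \cite{WZ} and Dyatlov \cite{Dy}. The new point is that one operator serves both families of waves. On fast waves its symbol is such a defining function. On Alfv\'en waves it is the Lagrangian derivative $e$.

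Section \ref{sect3} describes the characteristics and introduces $G$. Section \ref{sect4} proves Theorem \ref{T}. In Section \ref{sect5} we apply it to $\p_tF$ and prove Theorem \ref{th1}. Section \ref{sect6} proves Theorem \ref{th2}. The construction of $G$ is given in Appendix \ref{app}.

\section{Preliminaries}\label{sect3}

\subsection{Spectral analysis of the linearized system}
The eigenvalues of \eqref{symbol} are
\begin{equation}\label{eig}
\lambda_1=\zeta_n,\qquad\lambda_{2,3}=\zeta_n\pm\zeta_e,\qquad\lambda_{4,5}=\zeta_n\pm\sqrt{\zeta_e^2+|\zeta_\perp|^2}.
\end{equation}
Indeed, suppose $\zeta_\perp\ne0$, and split $u$ and $v$ into their parts along and across $\zeta_\perp$. The parts across $\zeta_\perp$ form a $2\times2$ block with constant eigenvectors and eigenvalues $\lambda_{2,3}$. The remaining $3\times3$ block has the distinct eigenvalues $\lambda_1,\lambda_4,\lambda_5$. Hence
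\begin{equation}\label{diag}
p=\sum_{l=1}^5\lambda_l\Pi_l\qquad\text{on }\{\zeta_\perp\neq0\},
\end{equation}
with mutually orthogonal projections $\Pi_l$ that are smooth functions of $(\zeta_e,\zeta_\perp)$.

The eigenvalue $\lambda_1$ transports the constraint, and $\lambda_{2,3}$ give the Alfv\'en waves. The fast waves follow the light cone of $g$ whatever $F$ is, because
\begin{equation}\label{cone}
\lambda_4\lambda_5=-g^{-1}(\zeta,\zeta).
\end{equation}

Let $Z_0=\p_x$, and let $Z_1,Z_2,Z_3$ be the Lie derivatives along the standard rotations of $S^2$. The rotations commute with $P_0$, and $[P_0,\p_x]+w'\p_x$ has order zero. Using \eqref{P} to eliminate $\p_th$, we find for $H=(Z_ih)_{0\le i\le3}$ that
\begin{equation}\label{comm}
\begin{aligned}
PZ_0h&=-w'Z_0h+O(\delta)H+O(1)h,\\
PZ_ih&=O(\delta)H+O(\delta)h,\qquad i=1,2,3 .
\end{aligned}
\end{equation}
So $\p_xh$ is damped, since $w'>0$. The term $O(\delta)H$ contains angular derivatives and prevents us from estimating $\p_xh$ alone. This is why $\p_x$ must be corrected.

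\subsection{Pseudodifferential operators}
Let $\Psi^l$ denote the operators of order $l$ in all four variables, with symbols bounded uniformly in $t$. We write $\delta\Psi^l$ when the symbol is $O(\delta)$. Homogeneous symbols are cut off near $\zeta=0$. All kernels are supported in a small fixed neighborhood of the diagonal, and the operators are only used at a fixed distance from the boundary of $[0,T]\times I\times S^2$.

We use the following facts \cite[Section 18.1]{Ho}.
\begin{itemize}
\item Operators in $\Psi^l$ map $H^l$ to $L^2$.
\item Principal symbols multiply under composition and pass to their adjoints under taking adjoints.
\item In a local frame, if $b$ is scalar, then $[i\Op(p),i\Op(b)]$ has principal symbol $i\{p,b\}$, where $\{p,b\}=\p_\zeta p\cdot\p_zb-\p_zp\cdot\p_\zeta b$ and $z$ is the base point.
\end{itemize}
Each resulting bound involves finitely many derivatives of the symbols. We take $k_0$ large enough for the finitely many bounds used below.

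From now on we write $\zeta=\sigma\,dt+\xi\,dx+\eta$, with $\eta\in T^*S^2$.

\begin{prop}\label{G}
Under the hypotheses of Theorem \ref{T}, with $\delta$ small, there is a real scalar symbol $\beta=\xi+O(\delta)|\zeta|$, homogeneous of degree one, with the following property. The operator $G=\p_x+i\Op(\beta-\xi)$, acting separately on $q$, $u$ and $v$, satisfies
\begin{equation}\label{Gcomm}
[P,G]=-w'G+\mathsf CG+\mathsf DP+P\mathsf B+\mathsf R,
\end{equation}
with $\mathsf B,\mathsf C,\mathsf D\in\delta\Psi^0$ and $\mathsf R\in\Psi^0$.
\end{prop}

The proof is in Appendix \ref{app}.

\section{Decay for the linearized system}\label{sect4}

In this section $\|\cdot\|$ is the norm of $L^2([0,T]\times I\times S^2)$, and
\[
\cN(\tau)^2=\int_0^\tau\|h(t)\|_{H^1}^2\,dt,\qquad \cN=\cN(T),\qquad \cI=\|h(0)\|_{H^2}.
\]
By \eqref{P}, $\cN$ also controls $\|\p_th\|$. The usual energy estimate gives
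\[
\|h(t)\|_{H^l}\le Ce^{C(t-s)}\|h(s)\|_{H^l},\qquad s\le t,\quad l=1,2 .
\]
We may therefore assume $T\ge4$, and we have
\begin{equation}\label{ends}
\cN\lesssim\cN(T-2),\qquad \|h\|_{H^2([0,2]\times I\times S^2)}\lesssim\cI .
\end{equation}

\subsection{The energy estimate}
The next lemma is a form of the red-shift estimate \cite{DR}.

\begin{lem}\label{LA}
There is a compact interval $I_0$, with $\{|w|\le\frac12\}\subset I_0\subset\{V>0\}$, such that for small $\delta$ and all $\tau\le T$,
\[
\|h(\tau)\|_{H^1}^2+\cN(\tau)^2\lesssim\cI^2+\int_0^\tau\!\!\int_{I_0\times S^2}|\na_Sq|^2 .
\]
\end{lem}

\begin{proof}
Let $W=(W_q,W_u,W_v)$ be any section, and let $\phi(x)>0$ be Lipschitz. Integrate $\phi\,PW\cdot W$ over a slice. The terms on $\p I$ have a good sign by Lemma \ref{local}, so
\begin{equation}\label{en}
\frac12\frac d{dt}\int\phi\,p(dt)W\cdot W+\int Q(W)\le\int\phi\,PW\cdot W+C\delta\int|W|^2 ,
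\end{equation}
where, by \eqref{P0},
\[
Q(W)=\frac{\phi w'}2\bigl(|W_u|^2+|W_v|^2-W_q^2\bigr)-\frac{\phi'}2\bigl(w|W|^2-2W_u\cdot W_v\bigr).
\]
Take $K=4\max w'$ and $c=\min\{\frac12,\frac{\min w'}{2K}\}$. Put $I_0=\{|w|\le1-c\}$ and $\phi=e^{-K\operatorname{dist}(x,I_0)}$. Outside $I_0$ we have $-\phi'=K\phi\operatorname{sgn}w$, and therefore
\[
Q(W)\ge\frac\phi2\Bigl((w'-Kc)\bigl(|W_u|^2+|W_v|^2\bigr)+\bigl(\tfrac K2-w'\bigr)W_q^2\Bigr).
\]
Thus $Q(W)\ge c'|W|^2-C\mathbf 1_{I_0}W_q^2$ on all of $I$, for some $c'>0$. We also have $Q(W)+\phi w'|W|^2\ge c'|W|^2$.

Apply \eqref{en} to $h$ and to $Z_1h,Z_2h,Z_3h$. Add a small multiple of \eqref{en} for $Z_0h$, which has the extra damping term in \eqref{comm}. For small $\delta$ the error terms are absorbed. What remains on the right is the integral of $q^2+|\na_Sq|^2$ over $I_0$, and \eqref{poinc} removes $q^2$.
\end{proof}

\subsection{The estimate of the pressure away from the photon sphere}
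We use a Morawetz multiplier, as in Blue's work on Maxwell fields \cite{Bl}.

\begin{lem}\label{LB}
Let $\kappa\in(0,1)$. If $\delta$ is small enough in terms of $\kappa$, then
\[
\int_0^T\!\!\int_{I_0\times S^2}x^2|\na_Sq|^2\le C\bigl(\kappa\cN^2+\cI^2\bigr),
\]
with $C$ independent of $\kappa$.
\end{lem}

\begin{proof}
Let $R=V\p_x-w\p_t=e_0-wn_0$, which is the derivative in the tortoise coordinate of $g_0$. Let $X=L\p_t+xR$, where $L$ is a large constant. Define
\[
\cJ_\mu=\p_\mu q\,Xq-\frac12X_\mu\,g^{-1}(dq,dq)+\frac V2q\,\p_\mu q-\frac14q^2\p_\mu V .
\]
We first compute with $g=g_0$. Passing to $g$ changes each formula below by $O(\delta)(q^2+|\p q|^2)$.

\smallskip
\noindent{\it The interior term.} The field $\p_t$ is Killing, and
\[
\tfrac12\bigl(\mathcal L_{xR}g_0\bigr)(\na q,\na q)=(Rq)^2+\tfrac12xV'\bigl(g_0^{-1}(dq,dq)-|\na_Sq|^2\bigr).
\]
Also $\dv(xR)=V+xV'$ and $\Box_{g_0} V=(VV')'$. Hence $\dv\cJ=(Xq+\frac V2q)\Box q+\mathcal B$, with
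\[
\mathcal B=(Rq)^2-\tfrac12xV'|\na_Sq|^2-\tfrac14(VV')'q^2 .
\]
By \eqref{w}, $V'=-2xy$ and $V''=2-4y$, so that
\[
\mathcal B=(Rq)^2+x^2y|\na_Sq|^2+\bigl(V(y-\tfrac12)-x^2y^2\bigr)q^2 .
\]
Apply \eqref{poinc} to three quarters of the second term. This gives
\begin{equation}\label{bulk}
\int_{S^2}\mathcal B\ge\int_{S^2}\Bigl(\tfrac14x^2y|\na_Sq|^2+b\,q^2-C\delta^2|h|^2\Bigr),
\end{equation}
where $b=x^2y(\frac32-y)+V(y-\frac12)$.

We claim that $b\ge0$ wherever $V\ge0$. We have
\[
27M^2V=3y^2-2y^3-9\Lambda M^2,\qquad 27M^2x^2=3(1-y)^2 .
\]
So $V\ge0$ forces $0<y<\frac32$, and the claim is clear for $y\ge\frac12$. For $y\le\frac12$,
\[
27M^2b\ge\tfrac34y-3y^2(\tfrac12-y)\ge\tfrac34y-\tfrac3{16}y>0 .
\]

\smallskip
\noindent{\it The term on a time slice.} We have
\begin{align*}
-\cJ^t={}&\tfrac14(L+x)(1-w)\bigl((n_0+e_0)q\bigr)^2+\tfrac14(L-x)(1+w)\bigl((n_0-e_0)q\bigr)^2\\
&+\tfrac12(L-xw)|\na_Sq|^2+\tfrac V2q\,n_0q-\tfrac14wV'q^2 .
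\end{align*}
Where $V\ge0$ we have $1\pm w\ge V/2$. By \eqref{poinc}, we can therefore fix $L\ge2\max_I|x|$ so large that $\int_{S^2}\cJ^t\le C\delta\int_{S^2}|h|^2$ there.

\smallskip
\noindent{\it The lateral terms.} We have
\[
\cJ^x=L\,Rq\,\p_tq+\tfrac x2\bigl((Rq)^2+(\p_tq)^2-V|\na_Sq|^2\bigr)+\tfrac V2q\,Rq-\tfrac14VV'q^2 .
\]
Substituting $R=-w\p_t+V\p_x$ and $w^2=1-V$ gives
\[
\cJ^x=(x-Lw)(\p_tq)^2+O(V)\bigl(q^2+|\p q|^2\bigr).
\]
Outside $I_0$, the coefficient $x-Lw$ is nonpositive for $x>0$ and nonnegative for $x<0$.

The integral of $1/V$ diverges at both horizons. So there is $V_\kappa>0$, depending only on $\kappa$, such that $\int dx/V\ge1/\kappa$ over each of the two components of $\{V\ge V_\kappa\}\setminus I_0$. By averaging, these components contain points $x_-<0<x_+$ with
\[
V(x_\pm)\int_0^T\!\!\int_{S^2}\bigl(q^2+|\p q|^2\bigr)\big|_{x=x_\pm}\le C\kappa\cN^2 .
\]
If $\delta\le V_\kappa$, it follows that $\pm\int_0^T\int_{S^2}\cJ^x|_{x=x_\pm}\le C\kappa\cN^2$, for the metric $g$ as well.

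\smallskip
Now integrate $\dv\cJ$ over $[0,T]\times[x_-,x_+]\times S^2$. By Lemma \ref{pressure}, the term containing $\Box_gq$ is at most $C\delta\cN^2$. With \eqref{bulk} we obtain
\[
\int_0^T\!\!\int_{I_0\times S^2}x^2|\na_Sq|^2\lesssim\cI^2+(\kappa+\delta)\cN^2+\delta\|h(T)\|_{H^1}^2 .
\]
Lemma \ref{LA} gives $\|h(T)\|_{H^1}^2\lesssim\cI^2+\cN^2$. Taking $\delta\le\kappa$ finishes the proof.
\end{proof}

\subsection{The gain of one derivative}
Let $\mu=\mu_1(t)\mu_2(x)$, with smooth factors taking values in $[0,1]$. The function $\mu_1$ is supported in $[\frac12,T-1]$, equals $1$ on $[1,T-2]$, and is nonincreasing for $t\ge1$. Its derivatives are bounded independently of $T$. The function $\mu_2$ vanishes near $\p I$, equals $1$ on a neighborhood of $\{|w|\le1\}$, and is nonincreasing in $|x|$ on each side of $0$. By \eqref{eig}, for small $\delta$,
\begin{equation}\label{sign}
-p(d\mu)\ge0\qquad\text{for }t\ge1 .
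\end{equation}

\begin{lem}\label{LC}
For small $\delta$ we have $\|\mu GH\|\lesssim\cN+\cI$.
\end{lem}

\begin{proof}
Put $W=(G-\mathsf B)H$. By \eqref{Gcomm},
\[
P(G-\mathsf B)=(G+\mathsf D)P+(\mathsf C-w')(G-\mathsf B)\quad\text{modulo }\Psi^0 .
\]
We insert \eqref{comm}. Since $G$ has a scalar principal symbol, its commutator with a matrix function lies in $\Psi^0$. We obtain
\begin{equation}\label{Weq}
PW+w'W+w'\mathsf EW=\mathsf C'W+\mathcal F .
\end{equation}
Here $\mathsf E$ is the projection onto the component coming from $Z_0h$, and $\mathsf C'\in\delta\Psi^0$. The remainder $\mathcal F$ is a sum of operators in $\Psi^0$ applied to $H$ and operators in $\Psi^1$ applied to $h$. Thus $\|\mu\mathcal F\|\lesssim\cN$. Moreover $[\mu,\mathsf C'](G-\mathsf B)\in\Psi^0$, so
\[
\|\mu\mathsf C'W\|\le C\delta\|\mu W\|+C\cN .
\]

Take the real part of the spacetime inner product of \eqref{Weq} with $\mu^2W$. By \eqref{P0},
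\[
\operatorname{Re}\langle(P+w')W,\mu^2W\rangle\ge\int\Bigl(\frac{w'}2-C\delta\Bigr)\mu^2|W|^2-\int\mu\,p(d\mu)W\cdot\overline W .
\]
By \eqref{sign}, the last term is nonnegative on $t\ge1$. By \eqref{ends}, its part on $t\le1$ is bounded by $C\cI^2$. The term $w'\mathsf EW$ has a good sign. Therefore
\[
\|\mu W\|^2\lesssim\delta\|\mu W\|^2+\cN\|\mu W\|+\cI^2 .
\]
For small $\delta$ this gives $\|\mu W\|\lesssim\cN+\cI$. Finally, $\|\mu\mathsf BH\|\lesssim\cN$.
\end{proof}

\subsection{The proof of Theorem \ref{T}}
Let $\mu_3(x)$ be a cutoff supported in the interior of $I_0$ and equal to $1$ near $0$. Put $q_i=\mu_1\mu_3Z_iq$ for $i=1,2,3$. Since $[G,\mu_1\mu_3]\in\Psi^0$, Lemma \ref{LC} gives $\|Gq_i\|\lesssim\cN+\cI$.

The symbol $\beta-\xi$ is real and $O(\delta)$. So $G+G^*$ and $[G,x]-1$ belong to $\delta\Psi^0$, and
\[
2\operatorname{Re}\langle Gq_i,xq_i\rangle=-(1+O(\delta))\|q_i\|^2 .
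\]
Together with Lemma \ref{LB}, this yields
\[
\|q_i\|^2\lesssim\|xq_i\|\,\|Gq_i\|\lesssim(\sqrt\kappa\,\cN+\cI)(\cN+\cI).
\]
This controls $\na_Sq$ near $x=0$ for $1\le t\le T-2$. Lemma \ref{LB} controls it on the rest of $I_0$, and \eqref{ends} controls it for $t\le1$. By \eqref{ends} and Lemma \ref{LA},
\[
\cN^2\lesssim\cN(T-2)^2\lesssim\cI^2+(\sqrt\kappa\,\cN+\cI)(\cN+\cI).
\]
The implied constant does not depend on $\kappa$. Fix $\kappa$ small, and then fix $\delta$. We get $\cN\lesssim\cI$. A second use of Lemma \ref{LA} gives $\|h(t)\|_{H^1}\lesssim\cI$ for $t\le T$. Since $h=e^{\delta t}[f]$, Theorem \ref{T} is proved. \qed

\section{The proof of Theorem \ref{th1}}\label{sect5}

Theorem \ref{T} needs $k_0$ derivatives of $F$. We recover them by interpolating between a decaying low norm and a slowly growing high norm, in the spirit of the two-tier energy method (see \cite{TW} for MHD). The essential point is that the growth rate does not depend on the order of the norm.

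\begin{lem}\label{high}
Let $C_0=\max w'+3$. For each integer $N\ge4$ there are $\delta_N,C_N>0$ with the following property. If $U\in C([0,T];H^N)$ solves \eqref{sh} and $|a|+\|U\|_{C^1([0,T]\times I\times S^2)}\le\delta_N$, then for $t\le T$,
\[
\|U(t)\|_{H^N}+\|\p_tU(t)\|_{H^{N-1}}\le C_Ne^{C_0t}\bigl(\|U(0)\|_{H^N}+|a|\bigr).
\]
\end{lem}

\begin{proof}
Let $U_{l,\gamma}=\p_x^lZ^\gamma U$, where $Z^\gamma$ is a product of $|\gamma|$ rotations and $l+|\gamma|\le N$. Solve \eqref{sh} for $\p_tU$, apply $\p_x^lZ^\gamma$, and multiply by $A^0$. The rotations commute with $P_0$, and $[\p_x^l,P_0]-lw'\p_x^l$ contains only the derivatives $\p_x^i$ with $i<l$. By Lemma \ref{local} and the Moser inequalities,
\[
A^\mu(U)\p_\mu U_{l,\gamma}+w'\bigl(l+\operatorname{diag}(0,1,1)\bigr)U_{l,\gamma}=\sum_{i<l}c_{l,i}(x)U_{i,\gamma}+\mathcal F_{l,\gamma}.
\]
Here the $c_{l,i}$ are fixed matrices, and $\|\mathcal F_{l,\gamma}\|_{L^2}\le C_N(\delta_N\|U\|_{H^N}+|a|)$.

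Put $\mathcal E=\sum_{l,\gamma}\epsilon^l\int A^0U_{l,\gamma}\cdot U_{l,\gamma}$ with $0<\epsilon<1$. The boundary terms and the terms containing $lw'$ have a good sign. Hence
\[
\mathcal E'\le\bigl(\max w'+1+C_N\sqrt\epsilon+C_{N,\epsilon}\delta_N\bigr)\mathcal E+C_{N,\epsilon}a^2 .
\]
Choose $\epsilon$ small and then $\delta_N$ small, so that the bracket is at most $C_0$. Gronwall's inequality bounds $U$, and \eqref{sh} then bounds $\p_tU$. As usual, the computation for $H^N$ solutions is justified by smoothing the data.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
We may assume $k\ge k_0$. Let $\delta$ be as in Theorem \ref{T}, and put $\alpha=\delta/2$. Choose $N\ge k+6$ so large that
\[
s:=\frac{k+1}{N-2}\quad\text{satisfies}\quad s(C_0+\delta)\le\alpha .
\]
Fix $\delta'>0$ so small that $|a|+\|U\|_{C^k([0,T]\times I\times S^2)}\le\delta'$ implies the hypotheses of both Theorem \ref{T} and Lemma \ref{high}. Put $\varepsilon=\|U(0)\|_{H^N}+|a|$. By \eqref{param}, $\|U\|_{H^N}$ and $\|F-\omega\|_{H^N}$ are comparable when they are small.

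\smallskip
\noindent{\it Step 1: global existence.} Suppose that the solution exists on $[0,T]$ and satisfies the bound by $\delta'$ there. The metric is stationary, and the flux of $F$ is constant because $dF=0$. Hence $f=\mathcal L_{\p_t}F$ solves \eqref{lin}. By \eqref{sh}, $\|f(0)\|_{H^2}\lesssim\varepsilon$. Theorem \ref{T} and Lemma \ref{high} give
\[
\|\p_tU(t)\|_{H^1}\lesssim\varepsilon e^{-\delta t},\qquad\|\p_tU(t)\|_{H^{N-1}}\lesssim\varepsilon e^{C_0t}.
\]
Since $k+2=(1-s)+s(N-1)$, interpolation yields
\begin{equation}\label{L1}
\|\p_tU(t)\|_{H^{k+2}}\lesssim\varepsilon e^{-\alpha t},\qquad\int_0^T\|\p_tU\|_{H^{k+2}}\,dt\lesssim\varepsilon .
\end{equation}
Thus $\|U(t)\|_{H^{k+2}}\lesssim\varepsilon$. Using \eqref{sh} for the time derivatives, and then the Sobolev embedding, we obtain
\[
|a|+\|U\|_{C^k([0,T]\times I\times S^2)}\le C\varepsilon .
\]
For small $\varepsilon$ this is less than $\delta'/2$. By continuity the solution is global, and \eqref{L1} holds for all times. In particular $F$ stays close to $\omega$, so $F_{\mu\nu}F^{\mu\nu}>0$.

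By \eqref{L1}, $F(t)$ converges in $C^k$ to a limit $F_\infty$, with $\|F(t)-F_\infty\|_{C^k}\lesssim\varepsilon e^{-\alpha t}$, and $\p_tF\to0$. Hence $F_\infty$ is a stationary solution with flux $4\pi$, and $\|F_\infty-\omega\|_{C^k}\lesssim\varepsilon$.

\smallskip
\noindent{\it Step 2: the limit does not depend on the datum.} In the variables \eqref{param}, admissibility reads
\[
\p_x\Theta+\dv_SE_e=0,\qquad\int_{S^2}\Theta=4\pi .
\]
These conditions are affine. So two small admissible data are joined by a segment of small admissible data. Let $F^\tau$, $0\le\tau\le1$, be the corresponding global solutions. Then $\p_\tau F^\tau$ solves \eqref{lin} at $F^\tau$. Applying Theorem \ref{T} and integrating in $\tau$, we find
\begin{equation}\label{lip}
\|F^1(t)-F^0(t)\|_{H^1}\lesssim e^{-\delta t}\|F^1(0)-F^0(0)\|_{H^2}.
\end{equation}
Thus all limits coincide. Let $F_a$ be the limit of the solution with datum $\omega$. By uniqueness this solution is axisymmetric, and so is $F_a$. For this datum $\varepsilon=|a|$. This proves part (1) and \eqref{conv}.

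\smallskip
\noindent{\it Step 3: proof of \eqref{stab}.} The definition of $F_a$ does not involve $k$. Apply part (1) with $N$ in place of $k$. After decreasing $\varepsilon_0$, it gives $\|F_a-\omega\|_{H^N}\lesssim|a|$. So $F_a$ is one of the solutions of Step 1, and \eqref{lip} with $F^0=F_a$ is \eqref{stab}.
\end{proof}

\section{The proof of Theorem \ref{th2}}\label{sect6}

We use the horizon conditions of Znajek \cite{Zn}, in the geometric form of \cite{GJ}. In this section $F=F_a$, and norms are taken in the physical metric $\mathbf g$.

The forms $\iota_{\p_\varphi}F$ and $\iota_{\p_t}F$ are closed. Write $\iota_{\p_\varphi}F=-d\psi$, with $\psi=0$ on the northern axis. The function $F(\p_\varphi,\p_t)$ is constant and vanishes on the axis. Hence $\psi$ depends only on $r$ and $\vartheta$. By Theorem \ref{th1},
\begin{equation}\label{psi}
\p_\vartheta\psi=\Theta\sin\vartheta,\qquad\Theta=1+O(a),
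\end{equation}
and on each sphere $\psi$ increases from $0$ to $2$.

Contracting $F\wedge F=0$ with $\p_t$ and $\p_\varphi$ shows that $\iota_{\p_t}F=\Omega_F\,d\psi$ off the axis, for some function $\Omega_F$. Thus $\p_t+\Omega_F\p_\varphi\in\ker F$, which is the definition of the angular velocity of the field lines. Since $\iota_{\p_t}F$ is closed and the level sets of $\psi$ are connected, $\Omega_F$ is a function of $\psi$.

By \eqref{FF}, the stress tensor
\[
\mathcal T(X,X')=\mathbf g^{-1}(\iota_XF,\iota_{X'}F)-\tfrac14\mathbf g(X,X')F_{\mu\nu}F^{\mu\nu}
\]
is divergence free. Moreover $\mathcal T(\na\psi,\p_\varphi)=0$. So the current $\chi(\psi)\mathcal T(\cdot,\p_\varphi)$ is conserved for every $\chi\in C_c^\infty(0,2)$.

The horizons are generated by $K_H=\p_t+\Omega_H\p_\varphi$ and $K_C=\p_t+\Omega_C\p_\varphi$. By \eqref{metric}, $\na r$ is a positive multiple of $K_H$ on the first horizon and a negative multiple of $K_C$ on the second. On each horizon the generator is orthogonal to $\p_t$ and $\p_\varphi$, so
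\[
\mathcal T(K_*,\p_\varphi)=(\Omega_*-\Omega_F)|d\psi|^2,\qquad
\mathcal T(K_*,\p_t)=-\Omega_F(\Omega_*-\Omega_F)|d\psi|^2,
\]
for $*=H,C$. Let $S_H$ and $S_C$ be the sections $t=0$ of the horizons. Equating the fluxes of the conserved current through the two horizons gives
\begin{equation}\label{znajek}
\int_{S_H}\chi(\psi)(\Omega_H-\Omega_F)|d\psi|^2\,dA=\int_{S_C}\chi(\psi)(\Omega_F-\Omega_C)|d\psi|^2\,dA .
\end{equation}

Since $K_*\psi=0$, the norm $|d\psi|$ may be computed on the section. The measure $|d\psi|^2dA$ is conformally invariant, and the metric that $g$ induces on the section is $g_{S^2}+O(a)$. By \eqref{psi}, the image of this measure under $\psi$ is
\[
2\pi\psi(2-\psi)\,(1+O(a))\,d\psi
\]
on both horizons, uniformly for $0<\psi<2$. As $\chi$ is arbitrary, \eqref{znajek} gives
\[
\Omega_H-\Omega_F=(1+O(a))(\Omega_F-\Omega_C).
\]
Hence $\Omega_F=\frac12(\Omega_H+\Omega_C)+O(a^2)$. Finally,
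\[
\mathcal P_L=\int_{S_H}(\Omega_H-\Omega_F)|d\psi|^2\,dA,\qquad
\mathcal P_E=\int_{S_H}\Omega_F(\Omega_H-\Omega_F)|d\psi|^2\,dA,
\]
and $\int_0^22\pi\psi(2-\psi)\,d\psi=8\pi/3$. The formulas of Theorem \ref{th2} follow. Since $r_H<r_C$, we have $\Omega_H^2-\Omega_C^2\ge ca^2$, and so $\mathcal P_E>0$ for small $a\ne0$. \qed

\appendix
\section{The proof of Proposition \ref{G}}\label{app}

\noindent{\it Step 1: an invariant hypersurface for the fast waves.}
By \eqref{metric},
\[
g^{-1}(\zeta,\zeta)=\mathcal R_a(x,\xi,\sigma,m)+\mathcal K_a,\qquad\mathcal R_0=\xi^2-(\sigma+w\xi)^2,
\]
where $\mathcal K_a$ does not depend on $t,\varphi,x$ or $\xi$. For $\sigma=1$, the Hamiltonian flow of $\mathcal R_0$ in the $(x,\xi)$ plane is
\[
\dot x=2\xi-2w(1+w\xi),\qquad\dot\xi=2w'\xi(1+w\xi).
\]
The origin is a saddle, and its stable manifold contains the whole segment $I\times\{0\}$.

By the stable manifold theorem with parameters, for small $a$ and $|m|\le4$ the flow of $\mathcal R_a$ is tangent to a graph $\xi=\Gamma(x,1,m)$ over $I$. The function $\Gamma$ is smooth in $(x,m,a)$ and vanishes for $a=0$. Set $\Gamma(x,\sigma,m)=\sigma\Gamma(x,1,m/\sigma)$. Since $\sigma$ and $m$ are conserved, and $\mathcal K_a$ Poisson commutes with $\xi-\Gamma$, we obtain
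\begin{equation}\label{inv}
\{g^{-1},\xi-\Gamma\}=0\qquad\text{on }\{\xi=\Gamma\}.
\end{equation}

\smallskip
\noindent{\it Step 2: the symbol $\beta$.}
Let $\chi(\sigma,\xi,|\eta|)$ be a smooth cutoff, homogeneous of degree zero. We take it equal to $1$ on $\{|\eta|\le2|\sigma|,\ |\xi|\le|\sigma|\}$ and supported in $\{|\eta|\le3|\sigma|,\ |\xi|\le2|\sigma|\}$. On its support $|m|\le|\eta|\le3|\sigma|$. Define
\[
\beta=\chi\,(\xi-\Gamma)+(1-\chi)\,\zeta_e=\xi+O(\delta)|\zeta| .
\]
We claim that
\begin{equation}\label{vanish}
\{\lambda_l,\beta\}=0\qquad\text{on }\{\beta=\lambda_l=0\},\qquad l=1,\dots,5 .
\end{equation}
On each of these sets $|\xi|\lesssim\delta|\zeta|$.

If $l\le3$, then also $|\sigma|\lesssim\delta|\zeta|$. So $\beta=\zeta_e$ near the set, and $\zeta_n=\zeta_e=0$ on it. This means that $\zeta$ annihilates $\ker F$. By the frozen-in law \eqref{frozen},
\[
\{\lambda_l,\beta\}=\{\zeta_n,\zeta_e\}=\zeta([n,e])=0 .
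\]

If $l\ge4$, then $|\sigma|=(1+O(\delta))|\eta|$. So $\beta=\xi-\Gamma$ near the set. The other fast eigenvalue does not vanish there, and \eqref{vanish} follows from \eqref{cone} and \eqref{inv}.

\smallskip
\noindent{\it Step 3: division.}
The operator $[P,G]+w'G$ has order one. Let $i\mathfrak r$ be its principal symbol. It suffices to find matrix symbols $C,D,B$ of degree zero and size $O(\delta)$ such that
\begin{equation}\label{div}
\mathfrak r=C\beta+Dp+pB .
\end{equation}
Their quantizations then satisfy \eqref{Gcomm}. Identity \eqref{div} is linear and pointwise. By a partition of unity, we may therefore work in a conic open set and in a local frame of $TS^2$ independent of $(t,x)$.

In such a frame, the principal and order zero parts of $G$ are $i\beta$ and a matrix symbol $b_0=O(\delta)$. Thus
\[
\mathfrak r=\{p,\beta\}+w'\beta+[p,b_0].
\]
The last term already has the form \eqref{div}. For $a=0$ and $F=\omega$ we have $\{p,\xi\}=-w'\xi$. Hence $\mathfrak r=O(\delta)|\zeta|$.

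Where $|\xi|\ge c|\zeta|$ for a fixed $c>0$, we divide $\mathfrak r$ by $\beta$. Where $p$ is uniformly invertible, we divide by $p$. By \eqref{eig}, for small $c$ these two regions cover the complement of the cone $\{|\xi|\le\frac12|\eta|,\ |\sigma|\le5|\eta|\}$.

It remains to treat a slightly larger cone. There $|\zeta_\perp|$ is comparable to $|\zeta|$, and \eqref{diag} holds. Put $S=\sum_l\{\Pi_l,\beta\}\Pi_l$. Applying the derivation $\{\cdot,\beta\}$ to the relations $\Pi_l\Pi_i=\delta_{li}\Pi_l$ gives $\{\Pi_l,\beta\}=[S,\Pi_l]$. Therefore
\[
\{p,\beta\}+w'\beta=\sum_l\mathfrak r_l\Pi_l+[S,p],\qquad\mathfrak r_l=\{\lambda_l,\beta\}+w'\beta .
\]
For $a=0$ and $F=\omega$, the functions $\zeta_e$ and $\zeta_\perp$ Poisson commute with $\beta=\xi$, and $\{\zeta_n,\xi\}=-w'\xi$. Hence $S=O(\delta)$ and $\mathfrak r_l=O(\delta)|\zeta|$.

In this cone the pair $(\beta,\lambda_l)$ can replace $(\xi,\sigma)$ as coordinates, with uniform bounds. By \eqref{vanish} and Taylor's formula,
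\[
\mathfrak r_l=c_l\beta+d_l\lambda_l,
\]
with symbols $c_l,d_l=O(\delta)$ of degree zero. Since $\lambda_l\Pi_l=\Pi_lp$, we conclude that
\[
\sum_l\mathfrak r_l\Pi_l=\Bigl(\sum_lc_l\Pi_l\Bigr)\beta+\Bigl(\sum_ld_l\Pi_l\Bigr)p .
\]
This proves \eqref{div}, and with it Proposition \ref{G}. \qed

\end{document}
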